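\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\x}{\mathbf x}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\N}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{A Chen-type theorem for tangent circles in integer Apollonian circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bounded primitive integer Apollonian circle packing has about $T^{\delta}$ pairs of tangent circles whose curvatures add up to at most $T$, where $\delta=1.3056\dots$. We prove that for $\gg T^{\delta}/\log T$ of these pairs the sum has at most two prime factors. The main step is a Bombieri--Vinogradov theorem for this sum over the whole orbit of the Apollonian group. Its level of distribution is $T^{\delta/2-\epsilon}$, which exceeds $T^{1/2}$.
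\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Start with four mutually tangent circles, one of which encloses the other three. Inscribe a circle in each gap, do the same in the new gaps, and continue forever. The result is a bounded Apollonian circle packing (ACP). Give the enclosing circle negative curvature. If the first four curvatures are integers, then so are all the others. Throughout, $P$ is such a packing, and we assume that it is primitive: its curvatures have no common factor.

The arithmetic of ACPs, taken up by Graham, Lagarias, Mallows, Wilks and Yan \cite{GLMWY} and by Sarnak \cite{Sar}, leads to two kinds of question. The first asks which integers occur as curvatures. Bourgain and Fuchs \cite{BF} showed that a positive proportion do, and Bourgain and Kontorovich \cite{BK1} that almost all admissible integers do. Haag, Kertzer, Rickards and Stange \cite{HKRS} found that there can be infinitely many exceptions. All of this work uses the binary quadratic form that describes the circles tangent to a given circle.

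The second kind of question concerns a typical circle. Kontorovich and Oh \cite{KO} proved that $P$ has asymptotically $cT^{\delta}$ circles of curvature at most $T$, where $\delta=1.3056\dots$. They also showed that $\ll T^{\delta}/\log T$ of them have prime curvature, and Fuchs and Sanden \cite{FS} conjectured an asymptotic formula of this order. Binary forms say little here, since only $O(T)$ of these circles touch any fixed circle. The affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS1,BGS2} does apply to the whole packing (see \cite{KO,MO}). It yields almost prime values of polynomials in the curvatures, but the number of prime factors depends on a spectral gap; see the survey \cite{Kon}. The work closest to ours is \cite{BK2}, where bilinear forms are used to go beyond the spectral gap. There Bourgain and Kontorovich obtain hypotenuses with at most four prime factors in thin orbits of Pythagorean triples whose dimension is nearly maximal.

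In this paper we take the sieve on an ACP as far as the parity problem allows, for the sum of the curvatures of two tangent circles. Implied constants may depend on $P$, on $\epsilon$ and on a choice of norm.

\begin{thm}\label{chen}
For $T$ large, there are
$$\gg \frac{T^{\delta}}{\log T}$$
pairs of tangent circles in $P$ for which the sum of the two curvatures is at most $T$ and is a prime or a product of two primes.
\end{thm}

The total number of tangent pairs with sum at most $T$ is of order $T^\delta$, so this is the order of magnitude expected for prime sums. The theorem rests on a level of distribution larger than $1/2$. Let $\OO\subset\Z^4$ be the orbit of curvature quadruples of $P$, defined in Section~\ref{group}. For a norm $|\cdot|$ on $\mathbb R^4$ and a class $\mathbf r\in(\Z/6\Z)^4$, put
$$\OO_{\mathbf r}(T)=\{\x\in\OO:\ |\x|\le T,\ \x\equiv\mathbf r\ (6)\}.$$
Define $\rho$ multiplicatively on squarefree integers prime to $6$ by
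$$\rho(p)=\frac{2p+1}{(p+1)^2}\quad\text{if }p\equiv1\ (4),\qquad \rho(p)=\frac1{p^2+1}\quad\text{if }p\equiv3\ (4).$$

\begin{thm}\label{bv}
For every $\epsilon>0$ there is an $\eta>0$ such that
$$\sum_{\substack{q\le T^{\delta/2-\epsilon}\\ (q,6)=1}}\mu^2(q)\,\Bigl|\#\{\x\in\OO_{\mathbf r}(T):\ q\mid x_1+x_2\}-\rho(q)\,\#\OO_{\mathbf r}(T)\Bigr|\ll T^{\delta-\eta}.$$
\end{thm}

These results fall short of the conjecture of Fuchs and Sanden in two ways: we do not separate primes from products of two primes, and we treat $x_1+x_2$ rather than a single curvature. We explain the second restriction at the end of the paper.

The sum $x_1+x_2$ is the norm of a Gaussian integer $\alpha$, and we study divisibility of $\alpha$ by ideals $\fd$. We cut almost every element of the Apollonian group into two long words with a short word between them. The error term for $\fd$ then becomes a matrix coefficient of $\SL_2(\Z[i]/\fd)$. The long words supply the two vectors. On average over $\fd$, the divisor bound shows that their norms are essentially bounded as soon as there are more than $\N\fd$ words. Any power saving from the short word is therefore enough, and we obtain one by comparison with the full group $\SL_2(\Z[i])$.

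Splitting group elements to create multilinear forms is an idea of Bourgain and Kontorovich \cite{BK1,BK2}. Our use of the divisor bound resembles Gallagher's larger sieve \cite{Gal}. Playing a lattice point count against the dimension of a representation goes back to Sarnak and Xue \cite{SX}. About the value of $\delta$ we need only $1.3<\delta<1.32$, which is due to Boyd \cite{Boyd}.

\subsection{The Apollonian group}\label{group}

The curvatures of four mutually tangent circles form a zero of the Descartes form
$$Q(\x)=2(x_1^2+x_2^2+x_3^2+x_4^2)-(x_1+x_2+x_3+x_4)^2.$$
Let $S_j$ be the involution that replaces $x_j$ by $2\sum_{k\ne j}x_k-x_j$. The Apollonian group is $A=\langle S_1,\dots,S_4\rangle$. Fix an ordered configuration of four mutually tangent circles of $P$ that includes the enclosing circle. Let $\x_0$ be its vector of curvatures, and put $\OO=A\x_0$. The elements $\gamma\in A$ correspond bijectively to the configurations of four mutually tangent circles in $P$, and $\gamma\x_0$ lists the curvatures. The configurations with given first and second circles form a coset $\langle S_3,S_4\rangle\gamma$. For this and the following geometry see \cite{GLMWY,KO}.

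The rays in the component of $\{Q<0\}$ containing $o=(1,1,1,1)$ form a model of $\mathbb H^3$. In it, $S_j$ is the reflection in the boundary of the half-space $H_j=\{x_j>\sum_{k\ne j}x_k\}$. In the compactification of $\mathbb H^3$, the closures of $H_j$ and $H_k$ meet only at the ideal point $\mathbf e_j+\mathbf e_k$. Each element of $A$ is a unique reduced word in the $S_j$, and a word whose leftmost letter is $S_j$ sends $o$ into $H_j$. The linear form $x_1+x_2$ has the same stabilizer as $\mathbf e_3+\mathbf e_4$, namely $\langle S_3,S_4\rangle$.

Put $\|\gamma\|=e^{d(o,\gamma o)}$. This is submultiplicative and comparable to the largest entry of $\gamma$. Every $\gamma o$ has positive coordinates, while $\x_0$ has a negative one, so $\x_0$ is not a limit point of $A$. Using the bilinear form attached to $Q$, we deduce that
\begin{equation}\label{size}
|\gamma\x_0|\asymp|Q(\gamma\x_0,o)|=|Q(\x_0,\gamma^{-1}o)|\asymp\|\gamma\|.
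\end{equation}
In particular the stabilizer of $\x_0$ is finite, so sums over $\OO$ and over $A$ differ by a constant factor.

We quote two results about the reduction $\OO\bmod q$. The first is the effective orbit count of Lee and Oh \cite{LO}, in the version for congruence subgroups given by Mohammadi and Oh \cite{MO}. The uniform spectral gap that it requires comes from \cite{BGS2} and Varj\'u's appendix to \cite{BK1}.

\begin{lemma}[Lee, Mohammadi, Oh]\label{count}
For each norm there are $c,C_0,\eta_0>0$ such that, for all squarefree $q\geq1$ and all $\mathbf y\in\OO\bmod q$,
$$\#\{\x\in\OO:\ |\x|\le T,\ \x\equiv\mathbf y\ (q)\}=\frac{cT^{\delta}}{\#(\OO\bmod q)}+O(q^{C_0}T^{\delta-\eta_0}).$$
\end{lemma}

\begin{lemma}[Fuchs \cite{Fuchs}]\label{strong}
Let $q$ be squarefree and prime to $6$. Then $\OO\bmod 6q$ is the product of $\OO\bmod 6$ and the sets $\{\x\in\mathbb F_p^4\setminus\{0\}:Q(\x)=0\}$ for $p\mid q$.
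\end{lemma}

Lemma~\ref{count} and (\ref{size}) give
\begin{equation}\label{ball}
\#\{\gamma\in A:\ \|\gamma\|\le R\}\ll R^{\delta}.
\end{equation}

\section{A preliminary upper bound}\label{prelim}

In this section we introduce the Gaussian integer $\alpha$, describe how words can be cut, and show that $\alpha$ rarely has a large rational divisor or a large square divisor.

For $\x=(a,b,c,d)$ put $B=(d-a-b-c)/2$ and
$$h(\x)=\begin{pmatrix}a+b&B+ia\\ B-ia&a+c\end{pmatrix},\qquad\text{so that}\qquad Q(\x)=-4\det h(\x).$$
The next lemma is a form of the familiar spin parametrization (see \cite{Fuchs}). The number $\alpha$ is what Kocik \cite{Koc} calls a tangency spinor. We call a word even or odd according to its length.

\begin{lemma}\label{spin}
\begin{enumerate}
\item For $\x\in\OO$ there is a primitive column vector $z(\x)=(\alpha(\x),\beta(\x))^{\mathrm T}\in\Z[i]^2$, unique up to a unit, with $h(\x)=z(\x)z(\x)^*$. In particular $x_1+x_2=|\alpha(\x)|^2\neq0$.
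\item There is an injective homomorphism $\gamma\mapsto g_\gamma$ from the even words to $\mathrm{PSL}_2(\Z[i])$ such that $z(\gamma\x)=g_\gamma z(\x)$ up to a unit. The operator norm of $g_\gamma$ satisfies $|g_\gamma|^2\asymp\|\gamma\|$.
\item For each $\gamma\in A$ there is a primitive $v_\gamma\in\Z[i]^2$ with $|v_\gamma|^2\ll\|\gamma\|$ such that, up to a unit, $\alpha(\gamma\x)$ equals $\det(z(\x),v_\gamma)$ if $\gamma$ is even and its conjugate if $\gamma$ is odd. If $\det(v_\gamma,v_{\gamma'})=0$, then $\gamma'\in\langle S_3,S_4\rangle\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q(\x)=0$, the sum of the coordinates is even, so $h(\x)$ has entries in $\Z[i]$. It has rank one, and its diagonal entries are positive because $P$ is bounded. Hence $h(\x)=kzz^*$ with $z$ primitive and $k>0$. Choosing an integral row vector $\ell$ with $\ell z=1$ shows that $k=\ell h(\x)\ell^*$ is an integer. It divides $a$, $B$, $a+b$ and $a+c$, and so it divides $\x$. Thus $k=1$, which proves (1).

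A direct calculation shows that $S_4$ and the coordinate transpositions $(12)$, $(23)$, $(34)$ act by $h\mapsto g\bar hg^*$, where $g$ is respectively
$$\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}1&0\\-i&1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\-1&-1\end{pmatrix}.$$
Each $S_j$ is conjugate to $S_4$ by a permutation. So even words act by $h\mapsto ghg^*$ and odd words by $h\mapsto g\bar hg^*$, with $g$ integral of determinant $\pm1$. Multiplying $g$ by $i$ if necessary, we may take $\det g=1$. Since $h$ is a linear isomorphism from $\mathbb R^4$ to the Hermitian matrices, (2) follows.

The first row of $g$, or of $\bar g$ for odd words, provides $v_\gamma$. If $v_\gamma$ and $v_{\gamma'}$ are proportional, they differ by a unit. Then $(\gamma\x)_1+(\gamma\x)_2=(\gamma'\x)_1+(\gamma'\x)_2$ for all $\x\in\mathbb R^4$, which completes (3).
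\end{proof}

In particular,
\begin{equation}\label{para}
g_{S_3S_4}=\pm\begin{pmatrix}1&0\\-2&1\end{pmatrix}.
\end{equation}
Call a reduced word \emph{alternating} if it uses at most two letters. By (\ref{para}) and symmetry, an alternating word of length $k\geq1$ has norm $\asymp k^2$. For $L\ge2$, call a reduced word \emph{$L$-tame} if it has no alternating block of more than $L$ consecutive letters. A coset $\langle S_3,S_4\rangle\gamma$ contains at most $2L+1$ words that are $L$-tame.

\begin{lemma}\label{words}
\begin{enumerate}
\item If an $L$-tame word is cut in two as $\gamma=\gamma''\gamma'$, then $\|\gamma''\|\,\|\gamma'\|\ll L^4\|\gamma\|$.
\item For $T\geq2$, the number of words with $\|\gamma\|\le T$ that are not $L$-tame is $\ll L^{-1}T^{\delta}\log T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma=\tau''S_jS_kS_l\tau'$ is reduced and that $j,k,l$ are distinct. Then $d(o,\gamma o)$ is the distance from $S_kS_j\tau''^{-1}o\in S_kH_j$ to $S_l\tau'o\in H_l$. The closure of $S_kH_j$ lies in that of $H_k$ and does not contain $\mathbf e_k+\mathbf e_l$. It is therefore disjoint from the closure of $H_l$. So the geodesic between our two points passes within a bounded distance of $o$, and $\|\gamma\|\asymp\|\tau''\|\,\|\tau'\|$.

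Now write $\gamma=\tau''\sigma\tau'$, where $\sigma$ is a maximal alternating block of length at least $2$. At each end of $\sigma$, either the word stops or three consecutive letters are distinct. A single letter changes the norm by a bounded factor, so
\begin{equation}\label{mult}
\|\gamma\|\asymp\|\tau''\|\,\|\sigma\|\,\|\tau'\|.
\end{equation}
For (1) we may assume that both pieces are nonempty. Take $\sigma$ to contain the two letters next to the cut. Both parts of $\sigma$ have norm $\ll L^2$, and (\ref{mult}) gives the claim. For (2), take $\sigma$ of length $k>L$. By (\ref{ball}) and (\ref{mult}) there are $\ll(T/k^2)^{\delta}\log T$ choices of $(\tau'',\tau')$. Summing over $k$ finishes the proof.
\end{proof}

\begin{prop}\label{large}
Let $K\geq1$ and $T\ge2$. The number of $\x\in\OO$ with $|\x|\le T$ such that $\alpha(\x)$ is divisible by a rational integer greater than $K$, or by the square of an ideal of norm greater than $K$, is
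$$\ll K^{-1/30}\,T^{\delta}\log T.$$
\end{prop}

\begin{proof}
We first show that for every nonzero ideal $\fm$,
\begin{equation}\label{onemod}
\#\{\gamma\ \text{$L$-tame}:\ |\gamma\x_0|\le T,\ \fm\mid\alpha(\gamma\x_0)\}\ll L^7\,T^{\delta}(\N\fm)^{-\delta/2}.
\end{equation}
Put $Y=c(\N\fm)^{1/2}$ for a small constant $c$. We may assume $Y>1$, since otherwise the bound is trivial. We may also assume $\N\fm\ll T$, since otherwise the set is empty.

Write $\gamma=\gamma''\gamma'$, where $\gamma''$ is the shortest left segment of norm at least $Y$, or all of $\gamma$ if there is no such segment. Then $\|\gamma''\|\ll Y$. By Lemma~\ref{words}, $\|\gamma'\|\ll L^4T/Y$.

Fix $\gamma'$ and the parity of $\gamma''$. The divisibility condition says that $v_{\gamma''}$ is a multiple of the primitive vector $z(\gamma'\x_0)$ modulo $\fm$, or modulo $\bar\fm$ in the odd case. The determinant of two such vectors is divisible by this ideal and has absolute value $\ll Y$. It therefore vanishes if $c$ is small. By Lemma~\ref{spin}(3) there are $\ll L$ choices of $\gamma''$. The total is $\ll L(L^4T/Y)^{\delta}$, which gives (\ref{onemod}).

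We sum (\ref{onemod}) over the ideals in the statement and add the words that are not tame. This gives $\ll T^{\delta}(L^7K^{1-\delta}+L^{-1}\log T)$, and we take $L=2K^{1/30}$.
\end{proof}

\section{Proof of Theorem~\ref{bv}}\label{main}

From now on $\fd$ and $\fe$ denote squarefree ideals of $\Z[i]$ prime to $6$. Put
$$\psi(\fd)=\#\mathbb P^1(\Z[i]/\fd)=\prod_{\fp\mid\fd}(\N\fp+1).$$
We will deduce Theorem~\ref{bv} from its Gaussian version.

\begin{prop}\label{gauss}
For every $\epsilon>0$ there is an $\eta>0$ such that
$$\sum_{\N\fd\le T^{\delta/2-\epsilon}}\Bigl|\#\{\x\in\OO_{\mathbf r}(T):\ \fd\mid\alpha(\x)\}-\frac{\#\OO_{\mathbf r}(T)}{\psi(\fd)}\Bigr|\ll T^{\delta-\eta}.$$
\end{prop}

To isolate the main term, define
$$\Phi_\fe(\alpha)=\prod_{\fp\mid\fe}\bigl((\N\fp+1)\mathbf 1_{\fp\mid\alpha}-1\bigr).$$
Then
\begin{equation}\label{phi}
\mathbf 1_{\fd\mid\alpha}=\frac1{\psi(\fd)}\sum_{\fe\mid\fd}\Phi_\fe(\alpha),\qquad |\Phi_\fe(\alpha)|=\N\bigl(\gcd(\fe,\alpha)\bigr).
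\end{equation}
If $\alpha\ne0$ has $\tau(\alpha)$ ideal divisors, the second formula gives
\begin{equation}\label{divisor}
\sum_{\N\fe\le D}|\Phi_\fe(\alpha)|\ll D\,\tau(\alpha).
\end{equation}

Give $\mathbb P^1(\Z[i]/\fe)$ the uniform probability measure. Let $V_\fe$ be the tensor product over $\fp\mid\fe$ of the spaces of mean zero functions on $\mathbb P^1(\Z[i]/\fp)$. The group $\SL_2(\Z[i])$ surjects onto $\prod_{\fp\mid\fe}\SL_2(\Z[i]/\fp)$, and each factor is doubly transitive on its projective line. Hence $V_\fe$ is an irreducible unitary representation of $\Lambda=\mathrm{PSL}_2(\Z[i])$, of dimension $\N\fe$. For primitive $u\in\Z[i]^2$ put
$$\xi_{\fe,u}=\bigotimes_{\fp\mid\fe}\bigl((\N\fp+1)\mathbf 1_{[u]}-1\bigr)\in V_\fe.$$
One checks prime by prime that
\begin{equation}\label{coef}
\langle g\,\xi_{\fe,u},\xi_{\fe,v}\rangle=\Phi_\fe(\det(gu,v)).
\end{equation}
In Section~\ref{short} we sum (\ref{coef}) over $g$, and in Section~\ref{long} over $u$ and $v$. In Section~\ref{cut} we reduce Proposition~\ref{gauss} to such sums.

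\subsection{Cancellation over short words}\label{short}

We need a bound that holds for an arbitrary set of short words. It comes from the exponent $7/64$ towards the Ramanujan conjecture over $\mathbb Q(i)$.

\begin{lemma}[Blomer, Brumley \cite{BB}]\label{bb}
On a quotient of $\mathbb H^3$ by a congruence subgroup of $\SL_2(\Z[i])$, the spectrum of the Laplacian on $L^2$ functions of mean zero lies in $[s_0(2-s_0),\infty)$, where $s_0=39/32$.
\end{lemma}

\begin{lemma}\label{middle}
Let $1\le M\le\N\fe$, and let $\mathcal W$ be any set of even words of norm $\ll M$. Then for all $\xi,\xi'\in V_\fe$,
$$\Bigl|\sum_{\gamma\in\mathcal W}\langle g_\gamma\xi,\xi'\rangle\Bigr|\ll M^{\delta-1/25}\|\xi\|\,\|\xi'\|.$$
\end{lemma}

\begin{proof}
Let $\xi$ and $\xi'$ be unit vectors. We claim that for all $Y\geq1$,
\begin{equation}\label{second}
\sum_{g\in\Lambda,\ |g|^2\le Y}|\langle g\xi,\xi'\rangle|^2\ll\frac{Y^2}{\N\fe}+Y^{s_0}.
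\end{equation}
Take $Y\asymp M$. By Cauchy--Schwarz and (\ref{ball}), the claim bounds our sum by $\ll M^{(\delta+s_0)/2}$. This suffices, because $(\delta-s_0)/2>1/25$.

To prove (\ref{second}), let $W=V_\fe\otimes\overline{V_\fe}$, $w=\xi\otimes\bar\xi$ and $w'=\xi'\otimes\bar\xi'$. Then $\langle gw,w'\rangle=|\langle g\xi,\xi'\rangle|^2\geq0$. Let $j\in\mathbb H^3$ be the point fixed by $\mathrm{SU}(2)$, so that $d(j,gj)=2\log|g|$. Let $\varphi$ be the indicator function of the unit ball about $j$. Put $r=\log Y+2$ and
$$k(g)=\iint_{d(y,y')\le r}\varphi(y)\,\varphi(g^{-1}y')\,dy\,dy'.$$
Then $k\ge0$, $k(g)\gg1$ when $|g|^2\le Y$, and $\sum_gk(g)\ll Y^2$. It is therefore enough to bound $\sum_gk(g)\langle gw,w'\rangle$.

By Schur's lemma, the $\Lambda$-invariant components of $w$ and $w'$ have norm $(\N\fe)^{-1/2}$. They contribute $\ll Y^2/\N\fe$. Let $w_0$ and $w_0'$ be the remaining components, and set
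$$F(y)=\sum_{g\in\Lambda}\varphi(g^{-1}y)\,gw_0,\qquad F'(y)=\sum_{g\in\Lambda}\varphi(g^{-1}y)\,gw_0'.$$
These functions are $\Lambda$-equivariant and have $L^2$ norm $O(1)$ over $\Lambda\backslash\mathbb H^3$. If $\mathcal K$ denotes integration over balls of radius $r$, unfolding gives
$$\sum_gk(g)\langle gw_0,w_0'\rangle=\int_{\Lambda\backslash\mathbb H^3}\langle\mathcal KF,F'\rangle.$$
The coordinates of $F$ are functions on the principal congruence quotient of level $\fe$. They have mean zero, because the mean of $F$ is an invariant vector and is orthogonal to all invariant vectors. So Lemma~\ref{bb} applies to them.

At the point $s(2-s)$ of the spectrum, $\mathcal K$ acts by the scalar
$$4\pi\int_0^r\frac{\sinh((s-1)t)}{s-1}\,\sinh t\,dt.$$
This is $\ll e^{s_0r}\ll Y^{s_0}$, uniformly for $\operatorname{Re}s=1$ and for $1\le s\le s_0$. Hence (\ref{second}) holds.
\end{proof}

\subsection{Long words on average over the modulus}\label{long}

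\begin{lemma}\label{ends}
Let $U$ be a finite multiset of primitive vectors of length $\ll T$, in which each point of $\mathbb P^1(\mathbb Q(i))$ is represented at most $m$ times. Then
$$\sum_{\N\fe\le D}\Bigl\|\sum_{u\in U}\xi_{\fe,u}\Bigr\|^2\ll T^{o(1)}D\,(\#U)^2+mD^2\,\#U.$$
\end{lemma}

\begin{proof}
By (\ref{coef}), the left side is $\sum_{u,u'}\sum_\fe\Phi_\fe(\det(u,u'))$. At most $m\,\#U$ pairs have determinant zero, and each contributes $\ll D^2$. By (\ref{divisor}) and the divisor bound, every other pair contributes $\ll DT^{o(1)}$.
\end{proof}

\subsection{Cutting up the orbit}\label{cut}

\begin{proof}[Proof of Proposition~\ref{gauss}]
Let $\mathcal G=\{\gamma\in A:\gamma\x_0\in\OO_{\mathbf r}(T)\}$. For $\mathcal B\subset\mathcal G$ write
$$\Sigma_\fe(\mathcal B)=\sum_{\gamma\in\mathcal B}\Phi_\fe(\alpha(\gamma\x_0)).$$
By (\ref{phi}), the sum in the proposition is
\begin{equation}\label{goal}
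\ll\log T\sum_{1<\N\fe\le T^{\delta/2-\epsilon}}\frac{|\Sigma_\fe(\mathcal G)|}{\N\fe}.
\end{equation}
With $C_0$ and $\eta_0$ as in Lemma~\ref{count}, put
$$\kappa=\min\Bigl(\epsilon,\frac1{10},\frac{\eta_0}{2(C_0+5)}\Bigr),\qquad M=T^{\kappa},\qquad R=(T/M)^{1/2},\qquad L=M^{1/12000}.$$
Then $R^{\delta}\ge T^{\delta/2-\epsilon}$. We may assume that $T$ is large.

\smallskip
\noindent\emph{Step 1: small moduli.}
Let $1<\N\fe\le M$ and $\fe\cap\Z=q\Z$. For $p\mid q$, the map $h$ identifies the nonzero zeros of $Q$ modulo $p$ with the nonzero singular Hermitian matrices over $\Z[i]/p$. Such a matrix has rank one modulo each $\fp\mid p$, so its column spaces give a point of $\prod_{\fp\mid p}\mathbb P^1(\Z[i]/\fp)$. The group $\SL_2(\Z[i]/p)$ permutes the matrices and is transitive on these points. So every point occurs equally often.

The point attached to $h(\x)$ is $[z(\x)]$. By Lemma~\ref{strong}, $\Phi_\fe(\alpha(\x))$ is therefore a function of $\x\bmod q$ with mean zero on the classes of $\OO\bmod6q$ above $\mathbf r$. Lemma~\ref{count} now gives $|\Sigma_\fe(\mathcal G)|\ll\N\fe\cdot q^{C_0+4}T^{\delta-\eta_0}$. These ideals contribute
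$$\ll M^{C_0+5}T^{\delta-\eta_0}\le T^{\delta-\eta_0/2}$$
to the sum in (\ref{goal}).

It remains to bound $E(\mathcal G)$, where
$$E(\mathcal B)=\sum_{M<\N\fe\le R^{\delta}}\frac{|\Sigma_\fe(\mathcal B)|}{\N\fe}.$$
The function $E$ is subadditive over disjoint unions. By (\ref{divisor}),
\begin{equation}\label{trivial}
E(\mathcal B)\ll T^{o(1)}\,\#\mathcal B.
\end{equation}

\smallskip
\noindent\emph{Step 2: three pieces.}
For $Y>1$, let $\mathcal C(Y)$ be the set of even words of norm at least $Y$ all of whose shorter even right segments have norm less than $Y$. These words have norm $\asymp Y$. Let $\mathcal D$ be the set of $L$-tame words of norm at most $CL^8R$, for a large constant $C$. Consider the products
\begin{equation}\label{product}
\gamma=\gamma_3\gamma_2\gamma_1,\qquad\gamma_1\in\mathcal C(R),\quad\gamma_2\in\mathcal C(M),\quad\gamma_3\in\mathcal D,
\end{equation}
that are reduced as written. A word has at most one such factorization, because reading it from the right determines $\gamma_1$ and then $\gamma_2$.

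Every $L$-tame $\gamma\in\mathcal G$ with $\|\gamma\|>T/L$ has such a factorization. Indeed, $T/L$ is much larger than $RM$, so the segments $\gamma_1$ and $\gamma_2$ exist. Two applications of Lemma~\ref{words}(1) then give $\|\gamma_3\|\ll L^8T/(RM)=L^8R$. By (\ref{ball}) and Lemma~\ref{words}(2), all but $O(L^{-1}T^{\delta}\log T)$ elements of $\mathcal G$ are of the form (\ref{product}).

\smallskip
\noindent\emph{Step 3: separating the pieces.}
Partition each of $\mathcal C(R)$, $\mathcal C(M)$ and $\mathcal D$ into classes. Words in one class have the same first and last letters, the same parity and the same reduction modulo $6$. As $4\times4$ matrices they also lie in one cube, of side $L^{-9}R$, $L^{-9}M$ or $L^{-1}R$ respectively. Each set has $\ll L^{144}$ classes, so there are $\ll L^{432}$ triples of classes.

Whether $\gamma=\gamma_3\gamma_2\gamma_1$ is reduced as written depends only on the triple of classes, and so does $\gamma\x_0\bmod6$. Within a triple, $|\gamma\x_0|$ varies by $O(T/L)$. Call a triple \emph{full} if all of its products are reduced and lie in $\mathcal G$. If $\gamma\in\mathcal G$ has a factorization (\ref{product}) whose triple is not full, then $|\gamma\x_0|=T+O(T/L)$. By Lemma~\ref{count}, there are $\ll T^{\delta}/L+T^{\delta-\eta_0}\ll T^\delta/L$ such $\gamma$. So (\ref{trivial}) gives
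\begin{equation}\label{reduce}
E(\mathcal G)\ll T^{\delta+o(1)}L^{-1}+L^{432}\max_{\mathcal B}E(\mathcal B),
\end{equation}
where $\mathcal B$ runs over the product sets of full triples.

\smallskip
\noindent\emph{Step 4: a full triple.}
Let the classes be $\mathcal B_1,\mathcal B_2,\mathcal B_3$. Define the multisets
$$U=\{z(\gamma_1\x_0):\gamma_1\in\mathcal B_1\},\qquad V=\{v_{\gamma_3}:\gamma_3\in\mathcal B_3\}.$$
By (\ref{ball}), $\#U\ll R^{\delta}$ and $\#V\ll L^{11}R^{\delta}$. A projective point occurs $O(1)$ times in $U$, because the stabilizer of $\x_0$ is finite. It occurs $O(L)$ times in $V$, by Lemma~\ref{spin}(3).

Put $\xi_{\fe,U}=\sum_{u\in U}\xi_{\fe,u}$, and define $\xi_{\fe,V}$ likewise. If the words of $\mathcal B_3$ are even, Lemma~\ref{spin} and (\ref{coef}) give
$$\Sigma_\fe(\mathcal B)=\sum_{\gamma_2\in\mathcal B_2}\langle g_{\gamma_2}\xi_{\fe,U},\xi_{\fe,V}\rangle.$$
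If they are odd, the right side equals $\Sigma_{\bar\fe}(\mathcal B)$, which makes no difference once we sum over $\fe$. For $M\le D\le R^{\delta}$ we apply Lemma~\ref{middle}, then Cauchy--Schwarz, then Lemma~\ref{ends}:
\begin{align*}
\sum_{D<\N\fe\le2D}\frac{|\Sigma_\fe(\mathcal B)|}{\N\fe}
&\ll\frac{M^{\delta-1/25}}{D}\Bigl(\sum_{\N\fe\le2D}\|\xi_{\fe,U}\|^2\Bigr)^{1/2}\Bigl(\sum_{\N\fe\le2D}\|\xi_{\fe,V}\|^2\Bigr)^{1/2}\\
&\ll T^{o(1)}M^{\delta-1/25}L^{11}R^{2\delta}=T^{\delta+o(1)}L^{11}M^{-1/25}.
\end{align*}
Sum this over dyadic $D$ and insert it in (\ref{reduce}). Since $M^{1/25}=L^{480}$, we obtain $E(\mathcal G)\ll T^{\delta+o(1)}L^{-1}$. As $L$ is a fixed positive power of $T$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bv}]
If $p\equiv3\ (4)$, then $p$ divides $|\alpha|^2$ exactly when it divides $\alpha$. If $(p)=\fp\bar\fp$ splits, then
$$\mathbf 1_{p\mid|\alpha|^2}=\mathbf 1_{\fp\mid\alpha}+\mathbf 1_{\bar\fp\mid\alpha}-\mathbf 1_{p\mid\alpha}.$$
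Multiplying over $p\mid q$, we find signs $c(\fd)=\pm1$ such that
$$\mathbf 1_{q\mid|\alpha|^2}=\sum_{\fd\cap\Z=q\Z}c(\fd)\mathbf 1_{\fd\mid\alpha},\qquad\rho(q)=\sum_{\fd\cap\Z=q\Z}\frac{c(\fd)}{\psi(\fd)}.$$
Each $\fd$ occurs for only one $q$. Moreover $\N\fd=qk$, where $k$ is the largest rational integer dividing $\fd$.

Put $K=T^{\epsilon/2}$. The ideals with $k\le K$ are covered by Proposition~\ref{gauss}, with $\epsilon/2$ in place of $\epsilon$. For the ideals with $k>K$ we bound the counts and the main terms separately. The counts add up to $\ll T^{\delta+o(1)}K^{-1/30}$, by Proposition~\ref{large} and the divisor bound. The main terms add up to $\ll T^{\delta}\log T\sum_{k>K}k^{-2}$. Both bounds save a power of $T$.
\end{proof}

\section{Proof of Theorem~\ref{chen}}\label{sieve}

We first choose the sequence to be sifted. A primitive zero of $Q$ has an even coordinate sum. It cannot have four odd coordinates, as one sees modulo $16$. So it has exactly two, and we order $\x_0$ so that $x_1+x_2$ is odd. This then holds throughout $\OO$, because $A$ acts trivially modulo $2$.

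Next, a direct calculation gives
\begin{equation}\label{swap}
|\alpha(S_2\x)|^2=|\alpha(\x)+2\beta(\x)|^2.
\end{equation}
Since $z(\x)$ is primitive, $3$ cannot divide both $\alpha$ and $\alpha+2\beta$. Hence there is a class $\mathbf r\in\OO\bmod6$ on which $x_1+x_2$ is prime to $6$. For a small constant $c_1>0$, put
$$a_n=\#\{\x\in\OO:\ |\x|_\infty\le T/2,\ \x\equiv\mathbf r\ (6),\ x_1+x_2=n\}\qquad(c_1T<n\le T).$$
Set $a_n=0$ for all other $n$, and let $X=\sum a_n$.

By (\ref{swap}), at least one of $\x$ and $S_2\x$ has its first two coordinates adding up to $\gg|\x|$. Apply this to all $\x\in\OO$ with $T/28<|\x|_\infty\le T/14$. If $c_1$ is small, we obtain $\gg T^\delta$ vectors in $\OO$ with $|\x|_\infty\le T/2$ and $x_1+x_2>c_1T$. On $\OO$, these two inequalities describe the difference of the balls of radius $T$ for the norms
$$2|\x|_\infty\qquad\text{and}\qquad\max\bigl(2|\x|_\infty,\ |x_1+x_2|/c_1\bigr).$$
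Applying Lemma~\ref{count} to both norms shows that $X\gg T^{\delta}$. Put $\theta=0.65<\delta/2$ and $\rho(2)=\rho(3)=0$. Applying Theorem~\ref{bv} to both norms gives
\begin{equation}\label{level}
\sum_{q\le T^{\theta}}\mu^2(q)\Bigl|\sum_{q\mid n}a_n-\rho(q)X\Bigr|\ll XT^{-\eta}.
\end{equation}
Since $\rho(p)=(1+\chi_{-4}(p))/p+O(p^{-2})$, this is a linear sieve problem.

Let $w=T^{\theta/4}$ and $\Pi=\prod_{p<w}(1-\rho(p))\asymp1/\log T$. Write $\sum^\flat$ for a sum over integers with no prime factor below $w$. We recall the linear sieve (\cite[Chapter 12]{FI}; see also \cite[Section 2]{MZ}). For a nonnegative sequence of size $X$, density $\rho$ and level $w^s$, the sifted sum lies between $(f(s)-o(1))X\Pi$ and $(F(s)+o(1))X\Pi$, up to the sum of the remainders. With $\gamma_0$ denoting Euler's constant,
$$f(4)=\tfrac12e^{\gamma_0}\log3,\qquad F(s)=2e^{\gamma_0}/s\quad(0<s\le3).$$

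We use Richert's weights \cite{Ri} in the form
$$W(n)=1-\sum_{\substack{p\mid n\\ w\le p<T^{1/2}}}\Bigl(1-\frac{2\log p}{\log T}\Bigr).$$
Apply the lower bound sieve to $(a_n)$ at level $T^\theta$, and the upper bound sieve to each $(a_{pn})$ at level $T^{\theta}/p$. By (\ref{level}), the total remainder is negligible. Summing over $p$ by Mertens' theorem for progressions modulo $4$, we obtain
$$\sideset{}{^\flat}\sum_n a_nW(n)\ge\frac{e^{\gamma_0}}2X\Pi\Bigl(\log3-\int_{\theta/4}^{1/2}\frac{\theta(1-2t)}{t(\theta-t)}\,dt-o(1)\Bigr).$$
The integral equals
$$\log\frac2\theta-(2\theta-1)\log\frac{3\theta}{4\theta-2}=\log\frac{40}{13}-\frac3{10}\log\frac{13}4<0.78<\log3.$$
Thus $\sum^\flat a_nW(n)\gg T^{\delta}/\log T$.

If $p^2$ divides $|\alpha|^2$ for a prime $p\ge w$, then $\alpha$ is divisible by $p$ or by the square of a prime ideal of norm $p$. By Proposition~\ref{large}, this happens for only $O(T^{\delta-\eta'})$ of our quadruples, for some $\eta'>0$. Since $W\le1$, we may discard them and assume that $n$ is squarefree. Primes $p\geq T^{1/2}$ would contribute nonpositive terms to the sum defining $W$. So a squarefree $n\le T$ with $k$ prime factors, all at least $w$, satisfies
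$$W(n)\le1-k+\frac{2\log n}{\log T}\le3-k.$$
Hence $W(n)>0$ forces $k\le2$. It follows that for $\gg T^{\delta}/\log T$ of our quadruples, $x_1+x_2$ has at most two prime factors.

It remains to pass from quadruples to pairs of circles. The configurations with given first and second circles form a coset $\langle S_3,S_4\rangle\gamma$. By (\ref{para}), the values of $x_1+x_3$ on this coset are the numbers $|\beta+2t\alpha|^2$ with $t\in\Z$, and each $t$ occurs twice. For our quadruples $|\alpha|^2>c_1T$ and $x_1+x_3\le T$, which leaves $O(1)$ values of $t$. So each pair of circles has been counted $O(1)$ times, and the theorem follows. \qed

\medskip

We close by pointing out where the form $x_1+x_2$ was used. Because it is a norm from $\Z[i]$, the relevant moduli are all the ideals of $\Z[i]$. There are about $D$ of these with norm up to $D$, and for this reason the divisor bound loses nothing in Lemma~\ref{ends}. Divisibility of a single curvature by $q$ is a condition in $\mathbb P^1(\Z[i]/q)$. Only about $\sqrt D$ ideals of norm up to $D$ are generated by rational integers, so the same argument loses a factor $\sqrt D$ there. An analogue of Theorem~\ref{chen} for single curvatures would need a further idea.

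\end{document}
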